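\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\hex}{hex}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Flexible Stability and Cocycle Expansion in Rank Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
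\maketitle

\begin{abstract}
A group is flexibly stable in permutations if each of its approximate actions on a finite set is close to a true action on a slightly larger set. Among higher rank lattices, this property was recently established for $\SL_d(\Z)$ and $\mathrm{Sp}_{2g}(\Z)$ in rank at least five.

We prove it for a family of lattices of \emph{rank two}. If $q=p^k$ and $k$ exceeds an absolute constant, then every torsion-free cocompact lattice in $\SL_3(\F_q((t)))$ is flexibly stable with a linear rate. Moreover, the quotients of the two-dimensional building by these lattices are cocycle expanders with permutation coefficients, with a constant that depends only on $q$.

The building has no three-dimensional faces, so the usual local-to-global arguments are unavailable. We replace them by a dimension count for lifted Reed--Solomon codes placed on the approximate cover.
\end{abstract}

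\section{Introduction}
\subsection{Background}
\paragraph{Stability in permutations.}
Assign a permutation of $N$ points to each generator of a finitely presented group $\Gamma$, and suppose that every relation holds on most points. The group is \emph{flexibly stable} if every such assignment is close to an action of $\Gamma$ on slightly more than $N$ points. The rate is \emph{linear} if the distance is at most a constant times the fraction of violations. The notion is due to Becker and Lubotzky~\cite{BL20}, who showed that for infinite sofic Kazhdan groups the extra points are necessary.

\paragraph{Cocycle expansion.}
Let $X$ be a finite complex with fundamental group $\Gamma$. Permutations on the edges of $X$ describe a cover of its underlying graph, and this is a cover of $X$ when the boundary of every triangle lifts to closed paths. Chapman and Lubotzky~\cite{CL23a,CL23b} call $X$ a \emph{cocycle expander with permutation coefficients} if the distance of a graph cover from the true covers is at most a constant times the fraction of lifts that fail to close. For a single complex this is flexible stability with a linear rate. For a family of complexes one asks for a common constant.

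\paragraph{Lattices of higher rank.}
Bowen and Burton~\cite{BB20} and Gohla and Thom~\cite{GT24} showed that flexible stability of suitable lattices yields non-sofic groups. With this in view, \cite{CL23b} proposed to prove cocycle expansion with permutation coefficients for quotients of Bruhat--Tits buildings. Very recently, Thom~\cite{Tho26} proved that $\SL_d(\Z)$ for $d\ge6$ and $\mathrm{Sp}_{2g}(\Z)$ for $g\ge5$ are flexibly stable. His proof uses bounded generation, and Kazhdan subgroups that contain a root subgroup in their center. These tools are not available for a cocompact lattice of rank two.

\paragraph{The difficulty in dimension two.}
For coefficients with the discrete metric, expansion of $1$-cochains follows from local-to-global theorems~\cite{KKL14,EK16,DM22,DD24}. These theorems need a complex of dimension at least three, because they rely on the fact that a tetrahedron cannot have exactly one violated triangle. A two-dimensional building is contractible and so has no finite $2$-cycles. Any finite pattern of violated triangles is therefore locally consistent.

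\subsection{Our contribution}
We prove stability for two-dimensional quotients, uniformly in the quotient and in the number of sheets.

\begin{theorem}[Main theorem, informal]
Let $q=p^k$ with $k$ sufficiently large, and let $\cB$ be the building of $\SL_3(\F_q((t)))$. The complexes $\Gamma\backslash\cB$, for $\Gamma$ a torsion-free cocompact lattice, form a family of cocycle expanders with permutation coefficients. In particular, every such $\Gamma$ is flexibly stable with a linear rate.
\end{theorem}

The family has bounded degree and includes two-dimensional Ramanujan complexes~\cite{LSV05}. The lattices are infinite Kazhdan groups of cohomological dimension two, and we know of no earlier flexibly stable group of this kind. In comparison with~\cite{Tho26}, the rank drops from five to two and the rate is linear.

\paragraph{Our technique.}
We first pass to a part of the graph cover in which every edge lies in most of its triangles. We then grow this part into a true cover, one edge or vertex at a time. Spectral arguments show that a typical missing vertex is surrounded by almost all of its link. The vertex can be put back unless some hexagon of that link lifts to an open path. So the main task is to show that such open hexagons are rare.

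\textbf{Key idea:} We place a code of high rate on the lifts of long straight paths. An open hexagon at the center of a big flat triangle forces two coordinates of every codeword to be equal, and one hexagon does this for a great many coordinates. In a fiber product of translates of the cover, these equalities become too numerous for the rate of the code.

\paragraph{Ideas from earlier work.}
Rank counts over a finite field, with polynomials that sum to zero on lines, were used to constrain permutations in~\cite{OAI26,ST26}. There they show that specially constructed groups are not residually finite, or not sofic. Our local codes are the lifted codes of Guo, Kopparty and Sudan~\cite{GKS13}. The initial cleaning adapts Kun's expander decomposition~\cite{Kun16} and the removal of fat faces in~\cite{KKL14,EK16}. In the growth step we set aside heavy faces and bound the second moment of the densities in links by global averaging. This follows the local versus global analysis of Kaufman and Mass~\cite{KM25}, see also~\cite{DD24}.

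\subsection{Discussion}
\paragraph{Other fields.}
Our lower bound on $k$ is very large, and we have not tried to reduce it. The field matters in two places: $\SL_3(\F_q)$ has to fix a vertex of the building, and lifted codes over $\F_q$ need rate close to one. The proof does not cover prime residue fields, $\SL_3(\mathbb{Q}_p)$, or $\SL_3(\Z)$.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and collects standard facts. In Section~\ref{sec:main} we state three propositions, deduce the main theorem from them, and then prove each one. The coding argument appears in Proposition~\ref{prop:hex}.

\section{Preliminaries}\label{sec:prelim}
\subsection{The building and its quotients}
Let $q=p^k$, $F=\F_q((t))$, $\cO=\F_q[[t]]$ and $G=\SL_3(F)$. The vertices of the building $\cB$ are the homothety classes of $\cO$-lattices in $F^3$, and they come in three types. Every edge lies in $q+1$ triangles. Every vertex link is the incidence graph of the projective plane over $\F_q$, which we call \emph{the plane}. It has $2n$ vertices, where $n=q^2+q+1$.

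A \emph{gallery} is a sequence of triangles in which consecutive ones are distinct and share an edge. Its \emph{type} is the word that records the type of the vertex changed at each step. We use the following standard facts~\cite{AB08}.
\begin{enumerate}[label=(\arabic*)]
\item Minimal galleries have reduced types, and any four consecutive letters of a reduced word include all three types.
\item $G$ is transitive on the galleries of a given reduced type.
\item The pointwise stabilizer of a half-apartment is transitive on the $q$ triangles outside it that contain a given edge of its boundary wall.
\end{enumerate}

Let $\Gamma<G$ be a torsion-free cocompact lattice and $X=\Gamma\backslash\cB$. We write $X(2)$ for the set of triangles and $X_u$ for the link of $u$. We name faces by their vertices as if $X$ were simplicial. Formally, such local statements are read over $\cB$, and all counts are made modulo $\Gamma$. By the arithmeticity theorem~\cite{Mar91,Ven88} and weak approximation, the commensurator of $\Gamma$ is dense in $G$.

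\subsection{Cochains and covers}
A \emph{cochain} $f$ assigns an element of $\Sym(N)$ to every oriented edge, with inverse permutations on opposite orientations. For $\sigma\in\Sym(N)$ and $\sigma'\in\Sym(N')$ with $N\le N'$, their distance is
\[
1-\frac{|\{i\in[N]:\sigma(i)=\sigma'(i)\}|}{N'}.
\]
The distance $d(f,f')$ of two cochains is the average of this over the edges. Let $\norm{\delta f}$ be the average over triangles of the fraction of points moved by the product of $f$ along the boundary. If $\norm{\delta f}=0$, then $f$ is a \emph{cocycle}. The constant $h_1(X,\Sym)$ is the largest $c$ such that $\norm{\delta f}\ge c\cdot\inf_{f'}d(f,f')$ for all $f$, where $f'$ ranges over cocycles of all degrees. If $h_1(X,\Sym)>0$, then $\pi_1(X)=\Gamma$ is flexibly stable with a linear rate~\cite[Theorem~1.3]{CL23a}.

A cochain is the same as a cover $Y$ of the graph of $X$ with numbered sheets. We call $Y$ a \emph{graph cover}. A lift of a closed path is either \emph{closed} or \emph{open}. A vertex of $Y$ is \emph{perfect} if all lifts of boundaries of triangles that start at it are closed.

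\paragraph{Partial covers.}
A \emph{partial cover} is a finite graph $Z$ with a locally injective map $v\mapsto\bar v$ to the graph of $X$. Its set of \emph{triangles} $Z(2)$ consists of the closed lifts of boundaries of triangles of $X$. A \emph{gap} is a pair $(v,\bar u)$ such that $\bar v\bar u$ is an edge of $X$ with no lift at $v$. We write $\gap(Z)$ for the number of gaps.

A \emph{boundary pair} is an edge $e$ of $Z$ together with a triangle of $X$ on $\bar e$ that does not lift to a triangle of $Z$ on $e$. We write $b(Z)$ for the number of boundary pairs. If $Z$ has no isolated vertices and $b(Z)=0$, then $Z$ is a true cover of $X$.

\subsection{Spectral expansion}
Throughout, $q$ is large and
\[
\lambda=q^{-1/2},\qquad \eta=q^{-1/10},\qquad \theta=\eta/6,\qquad \zeta=9\lambda^2/\eta^2=9q^{-4/5}.
\]
The normalized adjacency operator of the plane has eigenvalues $\pm1$ and $\pm\sqrt q/(q+1)$. This gives the following form of the expander mixing lemma.

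\begin{lemma}\label{lem:plane}
Let $M$ be a set of vertices of the plane, and let $d_M(x)$ be the fraction of the neighbors of $x$ that lie in $M$. Then $d_M\le|M|/n+\phi_M$ for a function $\phi_M\ge0$ with $\sum_x\phi_M(x)^2\le\lambda^2|M|$. In particular, if $|M|\le\theta n$, then at most $\zeta|M|$ vertices have $d_M(x)>\eta/2$.
\end{lemma}

\subsection{Lifted Reed--Solomon codes}
The next lemma is essentially from~\cite{GKS13}. We include a proof to show that it is uniform in $p$.

\begin{lemma}\label{lem:lifted}
For every $d$ and $\rho>0$ there is $k_1$ such that for $k\ge k_1$ the following holds. The functions $\F_q^d\to\F_q$ that sum to zero on every affine line form a subspace of codimension at most $\rho q^d$.
\end{lemma}
\begin{proof}
Consider a monomial with exponents $e_1,\dots,e_d\in[0,q-1]$. By Lucas' theorem, its restriction to a line involves only degrees $\sum f_i$, where each base $p$ digit of $f_i$ is at most that of $e_i$. It sums to zero unless some such degree is a positive multiple of $q-1$.

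Fix $c$ with $2^c\ge2d$, and split the digit positions into $\lfloor k/c\rfloor$ blocks of length $c$. Suppose that in some block the digits of every $e_i$ form a number at most $p^c/(2d)-1$. Multiplication by $p$ rotates the digits modulo $q-1$, so we may move this block to the top. Then $\sum f_i<q/2$, and the monomial sums to zero on all lines. The fraction of monomials with no such block is at most $(1-(4d)^{-d})^{\lfloor k/c\rfloor}$.
\end{proof}

\section{Cocycle expansion}\label{sec:main}
\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $k_0$ such that for every prime $p$ and every $q=p^k$ with $k\ge k_0$, there is $c(q)>0$ with the following property. Every torsion-free cocompact lattice $\Gamma<\SL_3(\F_q((t)))$ satisfies
\[
h_1(\Gamma\backslash\cB,\Sym)\ge c(q).
\]
Consequently, $\Gamma$ is flexibly stable in permutations with a linear rate.
\end{theorem}

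We fix a large absolute constant $r$, and then take $k_0$ large in terms of $r$. Constants in $O(\cdot)$, including the exponent in $q^{O(1)}$, do not depend on $r$, $q$ or $\Gamma$. Constants in $O_q(\cdot)$ may depend on $r$ and $q$.

\begin{definition}[Dense and nearly complete]
A partial cover $Z$ is \emph{dense} if every edge lies in at least $(1-\eta)(q+1)$ triangles and every vertex has at most $\theta n$ gaps. It is \emph{nearly complete} if it is nonempty, dense and connected, and $b(Z)\le q^{-r}|Z(2)|$.
\end{definition}

\begin{definition}[Moves]
There are two ways to enlarge a dense partial cover $Z$.
\begin{enumerate}[label=(\arabic*)]
\item Suppose that $(v,\bar u)$ and $(u,\bar v)$ are gaps, and that $v$ and $u$ have at least $(1-\eta)(q+1)$ common neighbors. An \emph{edge move} adds the edge $vu$.
\item Suppose that a subgraph $\Lambda\subseteq Z$ maps injectively into a link $X_{\bar u}$, misses at most $\theta n$ of its vertices, and has minimum degree at least $(1-\eta)(q+1)$. Suppose also that $(v,\bar u)$ is a gap for every $v\in\Lambda$. A \emph{vertex move} adds a vertex over $\bar u$ and joins it to all of $\Lambda$.
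\end{enumerate}
A vertex of $Z$ is \emph{active} if it receives a new edge in some move.
\end{definition}

A move keeps $Z$ dense. Each new edge creates at most $\eta(q+1)$ boundary pairs, while at least $(1-\eta)(q+1)/2$ boundary pairs disappear per new edge. So a move strictly decreases $b(Z)$, and it keeps a nearly complete $Z$ nearly complete. The graph $\Lambda$ has diameter at most five, since two steps from any vertex reach more than half of the vertices of its type.

\begin{definition}[Open hexagons]
An \emph{open hexagon} of $Z$ is an open lift of a non-backtracking closed path of length six in a vertex link of $X$. We write $\hex(Z)$ for their number.
\end{definition}

The theorem follows from three propositions.

\begin{proposition}[Finding a nearly complete part]\label{prop:core}
There is $\alpha=\alpha(q)>0$ such that the following holds. Let $V$ be a nonempty set of vertices of a graph cover. Suppose that at most $\alpha|V|$ of them are imperfect or have a neighbor outside $V$. Then the graph induced on $V$ has a nearly complete subgraph.
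\end{proposition}

\begin{proposition}[Few open hexagons]\label{prop:hex}
If $Z$ is nearly complete, then $\hex(Z)\le q^{O(1)-r/100}\,b(Z)$.
\end{proposition}

\begin{proposition}[Many moves]\label{prop:moves}
If $Z$ is nearly complete, then it has at least $q^{-r/200}\,b(Z)$ active vertices.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be a cochain of degree $N$ with $\norm{\delta f}=\varepsilon$. Its graph cover $Y$ has $O_q(\varepsilon|Y|)$ imperfect vertices, where $|Y|$ counts vertices. Let $Z$ be a maximal subgraph of $Y$, possibly empty, all of whose connected components are nearly complete.

Consider a move in a component of $Z$, and suppose that all the vertices of $Z$ that receive a new edge are perfect. For an edge move, the edge $vu$ is then present in $Y$. For a vertex move, all vertices of the connected graph $\Lambda$ have the same neighbor $u\in Y$ over $\bar u$. This $u$ is not in $Z$. Otherwise more than half of its neighbors would be joined to it in $Z$, and so would some vertex of $\Lambda$. In both cases the move can be made inside $Y$, contrary to maximality.

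Hence every active vertex is within distance five of an imperfect one. Proposition~\ref{prop:moves} gives $b(Z)=O_q(\varepsilon|Y|)$. A vertex with a gap lies on the edge of a boundary pair, because the plane is connected. So also $\gap(Z)=O_q(\varepsilon|Y|)$.

Let $V$ be the set of vertices outside $Z$. Only $O_q(\varepsilon|Y|)$ of them are imperfect or have a neighbor in $Z$. By Proposition~\ref{prop:core} and maximality, $|V|=O_q(\varepsilon|Y|)$. Thus $Z$ contains all but an $O_q(\varepsilon)$ fraction of the edges of $Y$.

Now perform moves on the components of $Z$, no longer inside $Y$. By Proposition~\ref{prop:moves} a move exists as long as there is a boundary pair. After at most $b(Z)$ moves we reach a true cover containing $Z$, of degree at most $(1+O_q(\varepsilon))N$. Add trivial sheets if its degree is below $N$, and number the fibers so that the vertices of $Z$ keep their numbers. The resulting cocycle $f'$ agrees with $f$ on every edge of $Z$, so $d(f,f')=O_q(\varepsilon)$.
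\end{proof}

\subsection*{Two lemmas on dense partial covers}
Equip the functions on $Z(2)$ with the counting inner product. Let $P_i$ be the projection that averages over triangles differing at most in their vertex of type $i$. Let $\Pi$ be the projection onto the constants.

\begin{lemma}\label{lem:mix}
Let $Z$ be dense and connected. If $P$ is a product of at most four of the $P_i$ in which all three occur, then $\norm{P-\Pi}=O(\eta)$.
\end{lemma}
\begin{proof}
The link of a vertex of $Z$ is a subgraph of the plane in which each vertex has lost at most an $\eta$ fraction of its edges. Its normalized biadjacency matrix arises from that of the plane in three steps: take a submatrix, subtract a matrix of norm at most $\eta$, and multiply on each side by a diagonal matrix of norm at most $(1-\eta)^{-1/2}$. Its second singular value is therefore at most $(\lambda+\eta)/(1-\eta)\le2\eta$.

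So the links are connected, and only the constants are fixed by all $P_i$. Moreover, $P_iP_j$ is within $2\eta$ of the projection onto the vectors fixed by $P_i$ and $P_j$. Put $Q_i=I-P_i$ and $Q=\sum Q_i$. The standard inequality for two projections~\cite{FNW92} gives $Q_iQ_j+Q_jQ_i\ge-2\eta(Q_i+Q_j)$. Hence $Q^2\ge(1-4\eta)Q$, that is, $Q\ge(1-4\eta)(I-\Pi)$. The commutators of the $P_i$ have norm at most $4\eta$, so $\norm{Q_iP}=O(\eta)$ for each $i$. It follows that $\norm{(I-\Pi)P}=O(\eta)$.
\end{proof}

\begin{lemma}\label{lem:short}
Let $Z$ be dense. Then $\gap(Z)\le n\,b(Z)$ and $\hex(Z)\le q^{O(1)}b(Z)$. Further, let $v,w,u$ be a path over two sides of a triangle. Then $vw$ is an edge of an open hexagon in each of these cases:
\begin{enumerate}[label=(\arabic*)]
\item $v$ has a neighbor $u'\ne u$ over $\bar u$;
\item $v$ and $u$ have neighbors $w_1$ and $w_2$ respectively, with $w_1\ne w_2$ and $\bar w_1=\bar w_2$.
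\end{enumerate}
\end{lemma}
\begin{proof}
A vertex with a gap lies on the edge of a boundary pair, which gives the first bound. If every edge of a lifted hexagon of $X_{\bar u}$ lies in a triangle toward $\bar u$, then the lift stays in the link of one vertex and is closed. This gives the second bound.

For the rest, note that a step of a random non-backtracking path in $X_{\bar u}$ leaves the link of a given lift of $\bar u$ with probability at most $2\eta$.

In case (1), choose a random hexagon of $X_{\bar u}$ through $\bar v\bar w$. With positive probability, its three edges beyond $\bar v$ lift to the link of $u'$, and its two edges beyond $\bar w$ lift to the link of $u$. The two endpoints are different, since no vertex is adjacent to both $u$ and $u'$.

In case (2), choose a random hexagon through $\bar w_1,\bar v,\bar w$. With positive probability, its other four edges lift to the link of $u$, two starting at $w$ and two starting at $w_2$. These lifts meet, which gives an open hexagon from $w_1$ to $w_2$.
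\end{proof}

\subsection*{Proof of Proposition~\ref{prop:core}}
We first find a subset of $V$ in which small sets expand well, and then delete its bad vertices and edges.

Let $B\subseteq V$ be the set of vertices that are imperfect or have a neighbor outside $V$. Add loops to the induced graph to make it $2n$-regular, and let $A$ be its normalized adjacency operator. Put $L=I-A$ and $\cE(\phi)=\ip{\phi}{L\phi}$, with the counting inner product.

\paragraph{The heat flow.}
Let $\phi:V\to[0,1]$. We follow \.Zuk's argument~\cite{Zuk03}. The variances of $\phi$ on the neighbors of $v$, summed over all $v$, equal $2\cE(\phi)-\norm{L\phi}^2$. By the spectral gap of the plane, the vertices outside $B$ contribute at most $\cE(\phi)/(1-\lambda)$ in total. A vertex $v\in B$ contributes at most $A\phi(v)$. Therefore
\[
\norm{L\phi}^2\ge\kappa\,\cE(\phi)-\ip{A\phi}{\one_B},\qquad \kappa=1-2\lambda.
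\]
Fix $\beta>0$ small in terms of $q$, and put $s_0=\log(1/\beta)$. For $W\subseteq V$ let
\[
\phi_s=e^{-sL}\one_W,\qquad \mu(W)=\int_0^{s_0}\ip{A\phi_s}{\one_B}\,ds.
\]
Then $\mu$ is a measure of total mass $s_0|B|$, and we choose $\alpha$ so that this is at most $\beta^2|V|$. The derivatives of $\cE(\phi_s)$ and $\norm{\phi_s}^2$ are $-2\norm{L\phi_s}^2$ and $-2\cE(\phi_s)$. Integrating gives
\begin{equation}\label{eq:heat}
\cE(\phi_{s_0})\le\beta|W|+2\mu(W),\qquad
\norm{\phi_{s_0}}^2\ge|W|-\frac{\cE(\one_W)+2\mu(W)}{\kappa}.
\end{equation}

\paragraph{Cutting into parts.}
Put $\vartheta=\theta/4$ and start with $V'=V$. As long as possible, choose a \emph{smallest} nonempty $W\subseteq V'$ with $\ip{\one_W}{A\one_W}\ge\vartheta|W|$. If $\mu(W)>\beta|W|$, discard $W$ from $V'$. At most $\beta|V|$ vertices are discarded in this way.

Otherwise \eqref{eq:heat} gives $\cE(\phi_{s_0})\le3\beta|W|$ and
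\[
\ip{\phi_{s_0}}{\one_W}=\norm{\phi_{s_0/2}}^2\ge\norm{\phi_{s_0}}^2\ge\vartheta|W|/2.
\]
So each set $U'=\{\phi_{s_0}>x\}$ with $\vartheta/8\le x\le\vartheta/4$ satisfies $|U'|\le8|W|/\vartheta$ and $|U'\cap W|\ge\vartheta|W|/4$. By averaging over $x$ and Cauchy--Schwarz, one of them has $O_q(\sqrt\beta\,|W|)$ outgoing edges. Declare $U=U'\cap V'$ to be a \emph{part}, and remove it from $V'$. By the minimality of $W$,
\begin{equation}\label{eq:sse}
\ip{\one_D}{A\one_D}<\vartheta|D|\qquad\text{for all nonempty }D\subseteq U\text{ with }|D|<\vartheta|U|/8.
\end{equation}
In total, $O_q(\sqrt\beta\,|V|)$ edges leave the parts and the discarded sets. When the process stops, at least half of the edge ends in $V'$ leave $V'$, so $|V'|=O_q(\sqrt\beta\,|V|)$. Hence some part $U$ has $|D_0|=O_q(\sqrt\beta\,|U|)$, where $D_0$ is the set of its vertices that lie in $B$ or have a neighbor outside $U$.

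\paragraph{Deleting vertices and edges.}
We grow a set $D\subseteq U$ of dead vertices, starting from $D_0$, and a set $E$ of marked edges, starting from $\emptyset$. The rules are as follows.
\begin{enumerate}[label=(\arabic*)]
\item Kill a vertex if more than $\theta n/2$ of its edges lead to dead vertices.
\item Kill a vertex if more than $\theta n/2$ of its edges are marked.
\item If neither rule applies, mark an edge between live vertices if more than $\eta(q+1)$ of its triangles contain a dead vertex or a marked edge.
\end{enumerate}
For a live vertex $v$, let $M_v$ be the set of vertices of its link that are dead or joined to $v$ by a marked edge. When $vw$ is marked, $|M_v|,|M_w|\le\theta n$, and either $d_{M_v}(w)>\eta/2$ or $d_{M_w}(v)>\eta/2$. Charge the edge to $v$ or $w$ accordingly. The sets $M_v$ only grow, so we may apply Lemma~\ref{lem:plane} at the last time that $v$ is charged. At all times this gives $|E|\le\zeta(2n|D|+2|E|)$, and so $|E|\le4\zeta n|D|$.

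Rule (2) thus kills at most $16\zeta|D|/\theta\le|D|/4$ vertices. If $D_0$ is nonempty and $|D|$ reaches $4|D_0|$, then rule (1) accounts for at least half of $D$. This gives $\ip{\one_D}{A\one_D}\ge\vartheta|D|$, contrary to \eqref{eq:sse}. So the process ends with $|D|\le4|D_0|$.

The live vertices and the unmarked edges between them form a dense partial cover. It has at least $|U|/2$ vertices and $O_q(\sqrt\beta\,|U|)$ boundary pairs. For small $\beta$, one of its components is nearly complete. \qed

\subsection*{Proof of Proposition~\ref{prop:hex}}
We show that an open hexagon forces many equalities in a code, and that the code allows only few.

\paragraph{Big triangles.}
Put $m=3r$. Let $\Delta$ be the flat triangle with vertices
\[
\langle e_1,t^ie_2,t^je_3\rangle,\qquad 0\le i\le j\le m.
\]
Its corners $x_0,x_1,x_2$ are given by the lattices $L_0\supset L_1\supset L_2$ with $(i,j)=(0,0),(0,m),(m,m)$. Its center $o$ has $(i,j)=(r,2r)$. We call $x_0$ the \emph{apex} and $S_0=x_1x_2$ the \emph{base}, and put $S_1=x_0x_1$, $S_2=x_0x_2$. Let $K_\Delta$ and $K_S$ be the pointwise stabilizers in $G$ of $\Delta$ and of a side $S$. Thus $K_\Delta$ consists of the matrices in $\SL_3(\cO)$ that are upper triangular modulo $t^m$.

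Let $g\in G$ have columns $g_1,g_2,g_3$. We \emph{frame} the base of $g\Delta$ by the generator $g_2$ of $gL_1/gL_2\cong\cO/t^m$. Framed bases correspond to cosets of a compact open subgroup $J$, and $K_{S_0}=JK_\Delta$.

Let $Y$ be a graph cover with $N$ sheets. A \emph{segment} is a lift to $Y$ of a framed base. A pair $(g,y)\in\Gamma\backslash G\times[N]$, taken with the uniform probability measure, stands for $g\Delta$ with the sheet $y$ over its apex. Lift $gS_1$ and $gS_2$ from there. Over the framed base, let $\sigma(g,y)$ be the segment that starts at the lift of $gx_1$, and let $\sigma'(g,y)$ be the one that ends at the lift of $gx_2$. The pair is \emph{open} if these segments differ, and $\tau(g,y)$ is the indicator of this event.

Let $H$ be the group of lower unitriangular matrices over $\F_q$. A segment is \emph{witnessed} if it equals $\sigma(g,y)$ for an open pair $(g,y)$ such that $(gh,y)$ is not open for any $h\in H\setminus\{1\}$. Let $\nu(g,y)$ be the indicator that $\sigma(g,y)$ is witnessed.

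\begin{lemma}\label{lem:witness}
Every graph cover satisfies $\E\nu\le q^3\E\tau$.
\end{lemma}

\paragraph{Completing $Z$.}
Let $Z$ be nearly complete, and write $b=b(Z)$. Number the fiber of $Z$ over each vertex $x$ by $[N_x]$, and put $N=\max_xN_x$. Over each edge $xx'$, extend the matching given by $Z$ to a permutation of $[\max(N_x,N_{x'})]$, and then by the identity to $[N]$. This gives a graph cover $Y\supseteq Z$.

The first extension adds at most $\gap(Z)$ edges in total. An open lift of the boundary of a triangle either uses one of them or lies in $Z$. So there are at most $q^{O(1)}b$ such lifts. Since $\Delta$ has $m^2\le q$ triangles,
\begin{equation}\label{eq:tau}
\E\tau\le \frac{q^{O(1)}\,b}{N|X(2)|}.
\end{equation}

\paragraph{Good pairs.}
The walls through $o$ cut $\Delta$ into six sectors. Remove from each the triangle at $o$, and call what remains a \emph{piece}. Each piece is convex and contains one edge of the hexagon $v_0,\dots,v_5,v_6=v_0$ around $o$. Three pieces \emph{face} the sides, and meet them in their middle thirds. We number the hexagon so that $v_0v_1$ belongs to the piece facing $S_0$, and the ray from $o$ through $v_0$ meets $S_0$ at the trisection point nearer to $x_2$. Slit the union of the pieces along this ray.

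Given $(g,y)$, transport $y$ to $gv_0$ along a fixed path in the slit region, and lift the hexagon from there. Call $(g,y)$ \emph{good} if this lift is an open hexagon of $Z$, and each piece lifts to triangles of $Z$ extending its edge of the hexagon. Let $\chi$ be the indicator of this event.

For a good pair the lifted pieces agree along five rays, by uniqueness of path lifting. They disagree along the slit. So a good pair is open. Moreover, the lifted sides $gS_1$, $gS_2$ and $\sigma(g,y)$ each meet the lifted piece that faces them along the middle third.

Hexagons come in six kinds, according to the types of the center and of the first vertex. Conjugation by $\mathrm{GL}_3(F)$ and the inverse transpose permute the kinds transitively. Replacing $\Gamma$ by its image, we may assume that at least a sixth of the open hexagons of $Z$ are of the same kind as the one in $\Delta$.

For a side $S$, let $\psi_S$ be the average of $\chi$ over all big triangles with the same lifted side. That is, we average over $gK_S$ and keep the sheet over $gx_0$ fixed, or the sheet over $gx_1$ when $S=S_0$.

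\begin{lemma}\label{lem:good}
We have $\E\chi\ge\hex(Z)/(12q^3N|X(2)|)$.
\end{lemma}

\begin{lemma}\label{lem:spread}
For each side $S$ we have $\E\psi_S^2\le q^{O(1)-r/100}\E\chi$.
\end{lemma}

We deduce the proposition and then prove the three lemmas.

\begin{proof}[Proof of Proposition~\ref{prop:hex}]
Put $\tau_h(g,y)=\tau(gh,y)$ and $\Psi=\max_S(\E\psi_S^2)^{1/2}$. A good pair is open, so
\[
\chi\le\chi\nu+\sum_{h\in H\setminus\{1\}}\chi\tau_h.
\]
The function $\nu$ depends only on the segment, and $K_{S_0}=JK_\Delta$. Hence, by Cauchy--Schwarz and Lemma~\ref{lem:witness},
\[
\E\chi\nu=\E\psi_{S_0}\nu\le\Psi\sqrt{q^3\E\tau}.
\]

Now let $h\ne1$. Its Bruhat decomposition in $\SL_3(\F_q)$ is $h=a\pi a'$, with $a,a'$ upper triangular and $\pi$ a monomial matrix that is not diagonal. For one of the groups $R=I+\cO E_{21}$ and $R=I+\cO E_{32}$, the conjugate $\pi^{-1}R\pi$ is upper triangular. Let $S$ be the side that $R$ fixes, which is $S_1$ or $S_2$ respectively. Since $a,a'\in K_\Delta$, we have
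\[
aRa^{-1}\subseteq K_S\cap hK_\Delta h^{-1}.
\]
So $\tau_h$ is invariant under $aRa^{-1}$. The orbit of $\Delta$ under this group contains $q^m$ of the $(q+1)q^{m-1}$ big triangles in $K_S\Delta$. The average of $\chi$ over the group is therefore at most $2\psi_S$, and $\E\chi\tau_h\le2\Psi\sqrt{\E\tau}$.

Altogether $\E\chi\le3q^3\Psi\sqrt{\E\tau}$. By Lemma~\ref{lem:spread}, $\E\chi\le q^{O(1)-r/100}\E\tau$. Lemma~\ref{lem:good} and \eqref{eq:tau} finish the proof.
\end{proof}

\subsubsection*{Proofs of Lemmas~\ref{lem:witness}, \ref{lem:good} and~\ref{lem:spread}}
\begin{proof}[Proof of Lemma~\ref{lem:witness}]
Take $k_0$ so large that Lemma~\ref{lem:lifted} holds with $d=3m$ and $\rho=10^{-3}$. We first show that for every lattice and every graph cover,
\begin{equation}\label{eq:absolute}
\E\nu\le8\rho.
\end{equation}

\emph{The code.} A framed base starting at $gx_1$ is determined by the surjection $gL_1\to\cO/t^m$ that has kernel $gL_2$ and sends $g_2$ to $1$. A framed base ending at $gx_2$ is determined by the primitive vector $t^mg_2\in gL_2/t^mgL_2$. So the segments that start at a given vertex of $Y$ are indexed by the primitive elements of $(\cO/t^m)^3\cong\F_q^{3m}$, and so are those that end at it.

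Let $\mathcal C$ be the space of $\F_q$-valued functions on segments that, at both ends, sum to zero on every affine $\F_q$-line of primitive elements. More than half of all elements are primitive. By Lemma~\ref{lem:lifted}, $\mathcal C$ has rate at least $1-4\rho$.

\emph{Forced equalities.} The subgroup $I+\F_qE_{21}$ of $H$ fixes $S_1$. It replaces $g_1$ by $g_1+xg_2$, and so replaces the surjection $g_2^*$ by $g_2^*-xg_1^*$. Hence on each left coset of this subgroup in $H$, the segments $\sigma(gh,y)$ start at one vertex and form an affine line. Likewise, $I+\F_qE_{32}$ fixes $S_2$ and replaces $t^mg_2$ by $t^mg_2+xt^mg_3$. On each of its left cosets, the segments $\sigma'(gh,y)$ end at one vertex and form an affine line. So every $\varphi\in\mathcal C$ satisfies
\[
\sum_{h\in H}\varphi(\sigma(gh,y))=0=\sum_{h\in H}\varphi(\sigma'(gh,y)).
\]
If $(g,y)$ is the only open pair among the $(gh,y)$, subtraction gives $\varphi(\sigma(g,y))=\varphi(\sigma'(g,y))$. Thus each witnessed coordinate of $\mathcal C$ is identically equal to some other coordinate. The rate of $\mathcal C$ is then at most $1-\E\nu/2$, which proves \eqref{eq:absolute}.

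\emph{Amplification.} Suppose that $\E\nu>q^3\E\tau$. Let $\nu(g)$ and $\tau(g)$ denote the averages over the sheets. They are functions on the finite set $\Gamma\backslash G/(J\cap K_\Delta)$. The Hecke operators of the commensurator act on this set as Markov operators that preserve the Haar measure. The commensurator is dense, so an average of finitely many of them has all entries positive. The powers of this average converge to the mean. Hence there are $\gamma_1,\dots,\gamma_\ell$ in the commensurator such that, for every $g\in G$,
\[
\frac12\E\nu\le\frac1\ell\sum_i\nu(\gamma_ig)\le2\E\nu,\qquad
\frac1\ell\sum_i\tau(\gamma_ig)\le2\E\tau.
\]
Repeating the list increases $\ell$, and adding trivial sheets to $Y$ scales $\nu(g)$ and $\tau(g)$ by a common factor. We may thus assume that
\[
\frac1{16}\le\ell(\E\nu+q^3\E\tau)\le\frac18,
\qquad\text{and so}\qquad \ell\E\nu\ge\frac1{32}.
\]

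View the cochain $f$ of $Y$ as a $\Gamma$-invariant cochain on $\cB$. The cochain $e\mapsto(f(\gamma_ie))_{i\le\ell}$ acts on $[N]^\ell$ and is invariant under a subgroup of finite index in $\Gamma$. So it defines a graph cover for that lattice. Fix a framed base $gJ$, and lift it using independent uniform sheets $y_1,\dots,y_\ell$.

Whenever coordinate $i$ is witnessed, fix $g'\in gJ$ that witnesses it, depending only on $i$ and $y_i$. Let $E_i$ be the event that coordinate $i$ is witnessed, while every other coordinate is not witnessed and is not open on any of the big triangles $g'h\Delta$, $h\in H$. Given $y_i$, the other coordinates have uniform sheets over the apex of $g'\Delta$. A union bound gives
\[
\Pr[E_i]\ge\nu(\gamma_ig)\bigl(1-2\ell\E\nu-2\ell q^3\E\tau\bigr)\ge\tfrac34\,\nu(\gamma_ig).
\]
The events $E_i$ are disjoint, and on each of them the segment of the product cover is witnessed. So the witnessed fraction in the product is at least $\frac38\ell\E\nu\ge\frac3{256}>8\rho$. This contradicts \eqref{eq:absolute}.
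\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
There are $q^3|X(2)|$ hexagons of the given kind in $X$, and $G$ is transitive on those in $\cB$. So the lifted hexagon is an open hexagon of $Z$ with probability at least $\hex(Z)/(6q^3N|X(2)|)$. Condition on this lift.

In each sector, order the triangles by gallery distance from the triangle at $o$, and lift them in this order. Each new triangle meets the part of the piece already lifted in one edge or two. In the second case, a lift along one edge contains the lift of the other, because $Z$ is locally injective. So we can fail only by reaching a triangle that is missing on a given edge of $Z$.

Such a triangle ends a minimal gallery in its sector, and the last wall crossed does not pass through $o$. The half-apartment behind that wall contains the hexagon and the earlier part of the gallery. Given these, the new triangle is therefore uniform among the $q$ choices, and it is missing with probability at most $2\eta$. The total probability of failure is at most $2\eta m^2\le1/2$.
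\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
The quantity $\E\psi_S^2$ is the probability that two independent big triangles on the same lifted side are both good. The big triangles on a side correspond to the points of $\mathbb P^1(\cO/t^m)$. If two points agree to order exactly $i$, the big triangles share the first $i$ rows along the side. Their remaining parts are mirror images in a common apartment. Given the first big triangle, $i>r/2$ has probability at most $q^{-r/2}$. This case contributes at most $q^{-r/2}\E\chi$.

Now fix a relative position with $i\le r/2$. The two pieces facing the side share their first $i$ rows. Beyond these rows, they form a rhombus with tips at the two centers, from which the two triangles at the tips have been removed. This region is convex. So it contains a minimal gallery between the triangles on the two hexagon edges, of some length $\ell$ with $r-3\le\ell\le4r$.

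If both pairs are good, the two lifted pieces agree on the shared rows, because both meet the lifted side along its middle third. So the gallery lifts to $Z$. Both of its ends lie in the set $T$ of triangles of $Z$ that contain an edge of an open hexagon.

The gallery has a fixed reduced type $i_1\cdots i_\ell$. Together with its starting sheet, it is uniform among $N|X(2)|q^\ell$ possibilities. The number of galleries of this type in $Z$ from $T$ to $T$ is at most $(q+1)^\ell\ip{\one_T}{P_{i_1}\cdots P_{i_\ell}\one_T}$. Apply Lemma~\ref{lem:mix} to consecutive blocks of four letters. The probability that both pairs are good is then at most
\[
\frac{2|T|}{N|X(2)|}\left(O(\eta)^{\lfloor\ell/4\rfloor}+\frac{|T|}{|Z(2)|}\right).
\]
Here $|T|\le6(q+1)\hex(Z)$, so the first factor is at most $q^{O(1)}\E\chi$ by Lemma~\ref{lem:good}. In the second factor, the first term is at most $q^{-r/100}$. The other term is at most $q^{O(1)-r}$, by Lemma~\ref{lem:short} and because $Z$ is nearly complete.
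\end{proof}

\subsection*{Proof of Proposition~\ref{prop:moves}}
Suppose that $Z$ has fewer than $q^{-r/200}b$ active vertices, where $b=b(Z)>0$. Call a count \emph{negligible} if it is at most $q^{O(1)}$ times the number of active vertices plus $\hex(Z)$. By Proposition~\ref{prop:hex}, and since $r$ is large, the negligible counts below are at most $q^{-10}b$. We will find a vertex move that involves no active vertex, which is absurd.

Write $\mathcal G=\gap(Z)$. A boundary pair either has a gap toward the third vertex at one of its ends, or falls under case (1) of Lemma~\ref{lem:short}. The pairs of the second sort are negligible in number, so $\mathcal G\ge b/(2q+2)$.

Let $M_v$ be the set of $\bar u$ such that $(v,\bar u)$ is a gap, and put $\omega(v)=|M_v|/n\le\theta$. Call the gap $(v,\bar u)$ \emph{heavy} if $d_{M_v}(\bar u)>\eta/2$. By Lemma~\ref{lem:plane}, there are at most $\zeta\mathcal G$ heavy gaps.

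Consider the $(q+1)\mathcal G$ triples $(v,\bar u,\bar w)$ in which $(v,\bar u)$ is a gap and $\bar v\bar u\bar w$ is a triangle. There are three cases:
\begin{enumerate}[label=(\alph*)]
\item $(v,\bar w)$ is a gap;
\item $v$ has a neighbor $w$ over $\bar w$, and $(w,\bar u)$ is a gap;
\item $v$ has a neighbor $w$ over $\bar w$, and $w$ has a neighbor $u$ over $\bar u$.
\end{enumerate}
We show that almost all triples are in case (b).

\paragraph{Case (c) is rare.}
If $u$ has a neighbor over $\bar v$, that neighbor is not $v$. Then $uw$ is an edge of an open hexagon by Lemma~\ref{lem:short}, and the number of such triples is negligible. Otherwise $(u,\bar v)$ is a gap. At most $2\zeta(q+1)\mathcal G$ triples have one of the gaps $(v,\bar u)$ and $(u,\bar v)$ heavy.

If neither is heavy, then over at least $(1-\eta)(q+1)$ vertices of $X$, both $v$ and $u$ have a neighbor. If these neighbors always coincide, there is an edge move and $v$ is active. If not, case (2) of Lemma~\ref{lem:short} applies. Both possibilities account for a negligible number of triples. So case (c) has at most a $3\zeta$ fraction of all triples.

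\paragraph{Case (a) is rare.}
Put $\Sigma=n\sum_v\omega(v)^2$. By Lemma~\ref{lem:plane},
\begin{equation}\label{eq:casea}
\sum_{\bar u\in M_v}d_{M_v}(\bar u)\le(\omega(v)+\lambda)|M_v|,
\end{equation}
so case (a) has at most a $\Sigma/\mathcal G+\lambda$ fraction of the triples. To bound $\Sigma$, give each triple the weight $\omega(v)/(q+1)$. The total weight is $\Sigma$. Case (a) has weight at most $(\theta+\lambda)\Sigma$ by \eqref{eq:casea}, and case (c) has weight at most $3\zeta\mathcal G$. Case (b) has weight at most
\[
\sum_{(v,w)}\omega(v)\,d_{M_w}(\bar v)\le\sum_{(v,w)}\omega(v)\omega(w)+\sum_{(v,w)}\omega(v)\,\phi_{M_w}(\bar v),
\]
where the sums run over the oriented edges of $Z$. By Cauchy--Schwarz, the last sum is at most $\lambda\sqrt{2\Sigma\mathcal G}\le\Sigma/4+2\lambda^2\mathcal G$.

For the other sum, let $\omega_i$ be the function on $Z(2)$ that evaluates $\omega$ at the vertex of type $i$. Then $\norm{\omega_i}^2\le(q+1)\Sigma$ and $\ip{\omega_i}{\one}\le(q+1)\mathcal G$. For distinct types $i,j,l$ we have $\ip{\omega_i}{\omega_j}=\ip{\omega_i}{P_jP_lP_i\omega_j}$. Every edge lies in at least $(q+1)/2$ triangles, so Lemma~\ref{lem:mix} gives
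\[
\sum_{(v,w)}\omega(v)\omega(w)\le O(\eta)\,\Sigma+O\!\left(\frac{q\,\mathcal G^2}{|Z(2)|}\right)\le O(\eta)\,\Sigma+\zeta\mathcal G.
\]
The last step uses $\mathcal G\le nb\le nq^{-r}|Z(2)|$. Adding the three cases yields $\Sigma\le\Sigma/2+O(\zeta)\mathcal G$. Hence the fraction $\xi$ of triples outside case (b) is $O(\zeta+\lambda)=O(q^{-1/2})$.

\paragraph{Finding a vertex move.}
Choose a random gap $(v,\bar u)$ and a random non-backtracking path of length three from $\bar v$ in $X_{\bar u}$. Lift the path from $v$ for as long as its steps are triples in case (b). Reversal is a bijection on such triples. So at each step, any given triple is encountered with probability at most $1/((q+1)\mathcal G)$. The lifting therefore fails with probability at most $3\xi$, and for at least half of the gaps it fails with probability at most $6\xi$.

Choose such a gap for which $v$ is not the middle vertex of an open hexagon and is not within distance three of an active vertex. These conditions exclude only a negligible number of gaps.

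Let $\Lambda_0$ be the union of the paths of length three that lift from $v$ in this way. In the plane, vertices at distance at most two are joined by a unique shortest path. Two lifted paths to the same vertex at distance three have the same endpoint, since otherwise they form an open hexagon with middle vertex $v$. So $\Lambda_0$ maps injectively into $X_{\bar u}$, and each of its vertices has a gap toward $\bar u$. The $(q+1)q^2$ paths have distinct last edges. Hence $\Lambda_0$ contains all but an $O(q^{-1/2})$ fraction of the edges of the plane.

Let $M_0$ be the set of vertices of the plane at which $\Lambda_0$ lacks more than an $\eta/2$ fraction of the edges. Then $|M_0|=O(q^{-1/2}n/\eta)\le\theta n/4$. Starting from $M=M_0$, add vertices with $d_M>\eta/2$ one at a time. By Lemma~\ref{lem:plane}, at most $\zeta|M|$ vertices have been added as long as $|M|\le\theta n$. So the process stops with $|M|\le2|M_0|$.

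Delete from $\Lambda_0$ the vertices over $M$. What remains misses at most $\theta n$ vertices of the plane and has minimum degree at least $(1-\eta)(q+1)$. It defines a vertex move within distance three of $v$, contrary to the choice of $v$. \qed

\end{document}
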